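\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Scalar curvature in rational rank two]{Nonnegative scalar curvature and arithmetic manifolds of rational rank two}
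\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C23, 22E40}

\begin{abstract}
We prove that an irreducible arithmetic manifold of $\Q$-rank two, whose group is not of type $E_6$, $E_7$ or $E_8$, carries no complete metric of nonnegative scalar curvature. Block and Weinberger excluded uniformly positive scalar curvature in this rank. Our result decides, for all classical groups, the one rank in which their theorem leaves the existence of complete positive scalar curvature metrics open. There is no restriction on the dimension.

The proof rests on a new obstruction for ends that fiber, with enlargeable fiber and arbitrary monodromy, over a hyperbolic manifold or over the double of the compact core of an arithmetic quotient attached to $\SL_2$ of a division algebra. The tools are coordinates built from harmonic measure and a smooth substitute for $\mu$-bubbles.
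\end{abstract}

\maketitle

\section{Introduction}

A locally symmetric manifold $M=\Gamma\backslash G/K$ of noncompact type has a natural metric with scalar curvature $R<0$. Deciding whether it also has a complete metric with $R>0$ is a standard test for obstructions coming from the fundamental group.

For closed $M$ the answer is no, by the work of Gromov and Lawson on enlargeable manifolds \cite{GL}. For noncompact arithmetic $M$, the answer depends on the $\Q$-rank. In $\Q$-rank one, $M$ is covered by the product of an enlargeable manifold and a line, so \cite{GL} again excludes $R>0$. Block and Weinberger discovered that the obstruction disappears in large rank.

\begin{theorem}[\cite{BW}]\label{thm:BW}
An irreducible arithmetic manifold carries a complete metric with $R\ge1$ if and only if its $\Q$-rank is at least three.
\end{theorem}

Chang \cite{Chang} later showed that these metrics are never in the coarse class of the locally symmetric one. Without the uniform lower bound, exactly one rank remains undecided.

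\begin{question}\label{q}
Can an arithmetic manifold of $\Q$-rank two carry a complete metric with $R>0$?
\end{question}

The obstruction in rank two has codimension two, and such obstructions are sensitive to uniformity. For instance, $\mathbb T^{n-2}\times\R^2$ has complete metrics with $R>0$ but none with $R\ge1$. We answer Question \ref{q} for all irreducible manifolds outside type $E$.

\begin{theorem}\label{thm:main}
Let $\mathbf G$ be a connected almost $\Q$-simple algebraic group of $\Q$-rank two whose absolutely simple factors are not of type $E_6$, $E_7$ or $E_8$. Let $K<\mathbf G(\R)$ be maximal compact and let $\Gamma<\mathbf G(\Q)$ be a torsion-free arithmetic subgroup. Then $M=\Gamma\backslash\mathbf G(\R)/K$ carries no complete metric with $R\ge0$.
\end{theorem}

Examples include $\SL_3$ and $\mathrm{Sp}_4$ over any number field, and all smooth orthogonal modular varieties of signature $(2,m)$, $m\ge5$, with torsion-free group. Among the latter are the $38$-dimensional period spaces of polarized K3 surfaces with level structure.

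\begin{corollary}
An irreducible arithmetic manifold of classical type carries a complete metric with $R\ge0$ if and only if its $\Q$-rank is at least three.
\end{corollary}

Here ranks zero and one use the rigidity statements of \cite{GL}. We do not settle Question \ref{q} for type $E$ or for general products of two manifolds of $\Q$-rank one; see Remark \ref{rem:E}.

Theorem \ref{thm:main} comes from an obstruction for ends, which needs two definitions.

\begin{definition}
A closed connected manifold $F^m$ is \emph{enlargeable} if, for a fixed metric and every $\varepsilon>0$, an open subset of some spin covering of $F$ has a proper $\varepsilon$-Lipschitz map of nonzero degree to $(-1,1)^m$. A point is allowed.
\end{definition}

Manifolds enlargeable in the sense of \cite{GL} have this property: restrict to the preimage of a chart of the sphere.

\begin{definition}\label{def:adm}
Let $B$ be a closed connected aspherical $k$-manifold, $k\ge2$, and let $\Pi=\pi_1(B)$. We call $B$ \emph{admissible} if there are a triangulation of $B$, a map $z$ from the vertices of $\widetilde B$ to $\R^k$, an open ball $U\subset\R^k$ and a constant $C$ such that:
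\begin{enumerate}
\item[(a)] under the simplexwise affine extension of $z$, only finitely many simplices meet $U$, and the degree over $U$ is nonzero;
\item[(b)] for every finite set $S$ of vertices,
\[\sum_{\gamma\in\Pi}\vol\big(U\cap\conv z(\gamma S)\big)\le C|S|^{k-1}.\]
\end{enumerate}
\end{definition}

The main theorem follows from the next two results.

\begin{proposition}\label{prop:adm}
The following manifolds are admissible.
\begin{enumerate}
\item Closed hyperbolic manifolds.
\item The double of the compact core of $\Gamma\backslash\Omega$, where $D$ is a finite-dimensional division algebra over $\Q$, $\Omega$ is the symmetric space of $\SL_2(D\otimes_\Q\R)$, and $\Gamma<\SL_2(D)$ is torsion-free and arithmetic.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:end}
Let $X$ be a smooth fiber bundle with admissible base $B$ and enlargeable fiber $F$. Then $X\times[0,\infty)$ carries no complete metric with $R\ge0$.
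\end{theorem}

No condition is imposed along $X\times\{0\}$. Taking $B$ to be a surface gives the following.

\begin{corollary}
A bundle with enlargeable fiber over an open three-dimensional handlebody of genus at least two has no complete metric with $R\ge0$ outside a compact set.
\end{corollary}

When the fiber is a point and $R\ge0$ everywhere, this is Gromov's handlebody conjecture. It was proved by You and Zhang (see \cite{YZ}), after results under additional hypotheses by Chodosh, Lai and Xu \cite{CLX} and by Lott \cite{Lott}.

We prove Theorem \ref{thm:end} by cutting the end $k$ times with ordered families of hypersurfaces of prescribed mean curvature, in the manner of Gromov's $\mu$-bubbles \cite{Gro}. The curvature inequality forces the product of their normal speeds to become large. Condition (b) makes this product, suitably weighted, small near the boundary. A Riccati inequality shows that it cannot grow so fast. Weighted graph deformations, and the use of the normal speed of an ordered family in both the curvature identity and the coarea formula, occur in the work \cite{OAI} on simplicial volume. Our version uses smooth graphs of bounded height, paired with Callias potentials, so no singularities arise.

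In Section 2 we prove Proposition \ref{prop:adm}. Section 3 constructs coordinates from harmonic measure. Section 4 proves Theorem \ref{thm:end}, and Section 5 deduces Theorem \ref{thm:main}.

\section{Proof of Proposition \ref{prop:adm}}

Let $\F\in\{\R,\mathbb C,\mathbb H\}$ and $e=\dim_\R\F$. Let $\Omega_N(\F)$ be the convex set of positive definite Hermitian $N\times N$ matrices of trace one. This is the symmetric space of $\SL_N(\F)$, which acts projectively by $x\mapsto gxg^*$.

Linear simplices in this model were studied by Savage \cite{Sav} and Bucher-Karlsson \cite{Buc}. The proof below uses the eigenvalue matching idea of Connell and Farb \cite{CF}; see also \cite{LS}.

\begin{lemma}\label{lem:hull}
Let $\Omega$ be $\Omega_N(\F)$ with $N$ even, or the Klein model of hyperbolic space, and let $k=\dim\Omega\ge2$. The convex hull of $m$ points of $\overline\Omega$ meets $\Omega$ in a set of invariant volume at most $Cm^{\lfloor k/2\rfloor}$.
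\end{lemma}

\begin{proof}
By the upper bound theorem \cite{McM}, a $k$-polytope with $m$ vertices has a triangulation with $O(m^{\lfloor k/2\rfloor})$ simplices and no new vertices. So it suffices to bound the volume of a simplex. This is classical for hyperbolic space, which includes $\Omega_2(\R)$. We may therefore assume $eN\ge4$. Each point of $\overline\Omega$ is a convex combination of $N$ matrices of rank one. After enlarging the polytope, we need only consider simplices with linearly independent vertices $v_iv_i^*$, $0\le i\le k$.

Put $x=\sum e^{\tau_i}v_iv_i^*$ and $s_i=e^{\tau_i}v_i^*x^{-1}v_i$, so that $\sum s_i=N$. At a given point, use invariance to arrange $x=I$. Then $I=\sum s_iP_i$, where the $P_i$ are orthogonal projections of rank one. On Hermitian matrices, with the real trace inner product, define
\[(TA)_i=\sqrt{s_i}\,\langle P_i,A\rangle,\]
and let $Q$ be the restriction of $T^*T$ to traceless matrices. Working modulo constant $\tau$, we may take $\xi=(\sqrt{s_i}\,d\tau_i)_i$ orthogonal to $\sqrt s=TI$. Differentiation gives
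\begin{equation}\label{eq:jac}
dx=T^*\xi,\qquad 2\,d\sqrt s=(1-TT^*)\xi .
\end{equation}
For traceless Hermitian $A$ and skew-Hermitian $Y$,
\begin{align}
\langle(1-Q)A,A\rangle&=\tfrac12\sum s_i|[A,P_i]|^2,\notag\\
\langle Q[A,Y],[A,Y]\rangle&=\sum s_i\langle[A,P_i],Y\rangle^2\le2|Y|^2\langle(1-Q)A,A\rangle.\label{eq:match}
\end{align}
In particular $0<Q\le1$. We claim that
\begin{equation}\label{eq:det}
(\det Q)^{1/2}\le C\det(1-Q).
\end{equation}

If this fails along a sequence, pass to a subsequence on which $Q$ and an orthonormal eigenbasis converge. Let $\alpha_1\le\dots\le\alpha_J$ be the eigenvalues of $1-Q$ that tend to zero, with eigenvectors $A_1,\dots,A_J$. In the limit, $QA_l=A_l$ and $Q[A_{l'},Y]=0$ for all $Y$. Thus $A_l\perp[A_{l'},Y]$, so the limiting $A_l$ commute. The first $j$ of them have at least $j+1$ joint eigenspaces, say of $\F$-dimensions $n_a$. The limit of the map
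\[(Y_1,\dots,Y_j)\longmapsto\sum_{l\le j}[A_l,Y_l]\]
is onto the off-diagonal blocks. Its rank is therefore $\frac e2\sum n_a(N-n_a)\ge\frac12eNj\ge2j$. By \eqref{eq:match}, far along the sequence the $2j$-th smallest eigenvalue of $Q$ is at most $C\alpha_j$. Hence $\det Q\le C\prod_{j\le J}\alpha_j^2$, which proves \eqref{eq:det}.

Now $1-Q>0$, so $\tau\mapsto s$ is strictly monotone, hence injective, modulo constants. By \eqref{eq:jac} and \eqref{eq:det}, the volume of the simplex is at most a constant times that of the sphere $\{|\sqrt s|^2=N\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:adm}]
In case (1), take a fine triangulation and let $z$ be the inclusion in the Klein model. Let $U$ be any relatively compact ball. Then (a) is clear. Since the action is proper, the sum in (b) is at most a constant times the invariant volume of $\conv z(S)$, and Lemma \ref{lem:hull} applies.

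In case (2), $\Omega=\prod\Omega_j$, where $\Omega_j=\Omega_{N_j}(\F_j)$ with $N_j$ even. We regard $\Omega$ as a convex subset of $\R^k$. A $D$-line $V\subset D^2$ determines half-dimensional subspaces $V_j\subset\F_j^{N_j}$. Set
\[\mathcal F_V=\prod_j\{x_j\in\overline\Omega_j:\operatorname{im}x_j\subset V_j\},\qquad
\beta_V(x)=\prod_j\frac{\det(x_j|_{V_j^\perp})}{(\det x_j)^{1/2}},\]
with determinants of real quadratic forms. By reduction theory in $\Q$-rank one \cite{BJ}, there is a $\Gamma$-invariant family of horoballs $\{\beta_V<c_V\}$ with disjoint closures whose complement $\Omega^0$ is cocompact. The compact core is $\Gamma\backslash\Omega^0$. Let $B$ be its double. Then $\widetilde B$ is a tree of copies of $\Omega^0$, called chambers, glued along horospheres. It is contractible, and $\Gamma<\Pi$ is the stabilizer of one chamber $\Omega^0$. Taking the $c_V$ small, choose a ball $U\Subset\Omega$ disjoint from all sets $\{\beta_V\le2c_V\}$.

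Triangulate $B$ finely, with the gluing locus as a subcomplex. For a vertex $v\in\Omega^0$ put $z(v)=v$. Any other vertex lies behind exactly one horosphere of $\Omega^0$, belonging to a line $V$, and we choose $z(v)\in\mathcal F_V$. Since $\Gamma$ acts freely, these choices can be made $\Gamma$-equivariantly.

We check (a). The convex hull of a set of small invariant diameter has small invariant diameter, uniformly over $\Omega$. Adding to $x_j$ a positive semidefinite matrix with image in $V_j$ does not increase $\beta_V$. Consequently every simplex not contained in $\Omega^0$ is mapped into some $\{\beta_V\le2c_V\}\cup\partial\Omega$, and misses $U$. On $\Omega^0$ the affine extension is uniformly close to the identity. This gives (a).

We check (b). Put $m=|S|$. Let $H_\gamma\subset\Omega$ be the product of the convex hulls of the projections of $z(\gamma S)$ to the factors, intersected with $\Omega$. This construction is $\Gamma$-equivariant, so the sum in (b) is at most
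\[C\sum_{\Gamma\gamma\in\Gamma\backslash\Pi}\vol_\Omega(H_\gamma).\]
Distinct cosets give distinct chambers $\gamma^{-1}\Omega^0$. If $S$ lies in at most two complementary components of this chamber, then $H_\gamma$ has volume zero, because in each factor two faces span a proper subspace. Every other chamber contains a point of $S$ or is a branch vertex of the subtree spanned by $S$. There are $O(m)$ such chambers. By Lemma \ref{lem:hull} the sum is $O(m^{1+\lfloor k/2\rfloor})$, which suffices when $k\ge3$.

If $k=2$, the faces are points. The number of distinct labels for a chamber is then at most its valence in the subtree plus the number of points of $S$ in it. These numbers add up to $O(m)$ over the chambers in question. Lemma \ref{lem:hull} gives the required bound $O(m)$.
\end{proof}

\section{Coordinates via harmonic measure}

Let $X\to B$ be as in Theorem \ref{thm:end}, and fix a complete metric $g$ on $E=X\times[0,\infty)$. Since $\widetilde B$ is contractible, the corresponding $\Pi$-cover of $E$ is
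\[\widehat E\cong F\times\widetilde B\times[0,\infty).\]
Let $q:\widehat E\to F$ be the projection. Fix a smooth proper function $\rho:E\to[0,\infty)$ with $\rho|_{\partial E}=0$ and $|\nabla\rho|\le1$, and lift it to $\widehat E$. Put
\begin{equation}\label{eq:d}
d=k-\tfrac34,\qquad\text{so that}\qquad d>k-1,\quad k+d^2<k^2 .
\end{equation}

\begin{proposition}\label{prop:coord}
There are constants $C_0$ and $C(r)$, $r>4$, with the following property. For all $r>4$ and $L>0$ there are an open set $Z\Subset\widehat E$ and smooth positive superharmonic functions $w,y_1^\pm,\dots,y_k^\pm$ near $\overline Z$ such that, with $\ell_i=\log(y_i^-/y_i^+)$ and $Z_0=Z\cap\{\rho<4\}$:
\begin{enumerate}
\item $(q,\ell,\rho):Z\to F\times(-L,L)^k\times(1,r)$ is proper and has nonzero degree;
\item $w\ge C_0^{-1}\exp(-\sum|\ell_i|)$;
\item $|\nabla\log w|,|\nabla\log y_i^\pm|\le C_0$ on $Z_0$, and $|\nabla\ell_i|\le C(r)$ on $Z$;
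\item $\int_{Z_0}w^d\le C_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the functions.} Choose $T$ with $\{\rho\le r\}\subset X\times[0,T-1]$, and let $\widehat E_T$ be the preimage of $X\times[0,T]$. Let $\chi_v$ be the barycentric coordinate of a vertex $v$ of $\widetilde B$, viewed on $\partial\widehat E$. Start Brownian motion at $x$, reflect it at the outer boundary, and let $p_v(x)$ be the expected value of $\chi_v$ at its first visit to $\partial\widehat E$. The $p_v$ are continuous, and are positive and harmonic in the interior. They satisfy $p_{\gamma v}(\gamma x)=p_v(x)$ and $\sum_vp_v=1$. The sum converges locally uniformly by Dini's theorem.

For $o\in U$ and $\xi\in\R^k$ define
\begin{gather*}
y_\xi=\sum_{\langle\xi,z(v)-o\rangle\le0}p_v,\qquad w=\inf_\xi y_\xi,\\
y_i^\pm=\inf\{y_\xi:\xi_1=\dots=\xi_{i-1}=0,\ \xi_i=\pm1\}.
\end{gather*}
Thus $w(x)=\min_{i,\pm}y_i^\pm(x)$ is Tukey's half-space depth of $o$ for the measure $\sum p_v(x)\delta_{z(v)}$. These functions are continuous on $\widehat E_T$. They are positive in the interior, because by (a) the point $o$ lies in the convex hull of finitely many labels. As infima of positive harmonic functions, they obey the Harnack inequality.

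Since $y_{\xi+\xi'}\le y_\xi+y_{\xi'}$ and $y_0=1$, we have $y_i^++y_i^-\ge\min_{j>i,\pm}y_j^\pm$, where an empty minimum is $1$. Descending induction on $i$ gives, for any numbers $K_i\ge1$,
\begin{equation}\label{eq:balanced}
y_i^\pm\le K_iy_i^\mp\ \text{ for all }i\quad\Longrightarrow\quad w\ge\prod(1+K_i)^{-1}.
\end{equation}

\emph{Step 2: the choice of $o$.} Fix $x_0$ with $\rho(x_0)=2$. Let $S$ consist of $m=\lceil C_k\varepsilon^{-1}\log(2/\varepsilon)\rceil$ independent samples from the distribution $(p_v(x_0))_v$. Then $\gamma S$ is a sample from $(p_v(\gamma x_0))_v$. By the $\varepsilon$-net theorem \cite{HW}, with probability at least $\frac12$ the set $z(\gamma S)$ meets every closed half-space of mass at least $\varepsilon$. If $w(\gamma x_0)\ge\varepsilon$, this implies $o\in\conv z(\gamma S)$. Taking expectations in (b),
\[\sum_\gamma\vol\{o\in U:w(\gamma x_0)\ge\varepsilon\}\le C\big(\varepsilon^{-1}\log(2/\varepsilon)\big)^{k-1}.\]
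Multiply by $\varepsilon^d$ and sum over dyadic $\varepsilon\le1$. As $d>k-1$, there is $o\in U$ with
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Pi}w(\gamma x_0)^d\le C,
\end{equation}
where $C$ does not depend on $T$. Fix this $o$. The Harnack inequality gives $\int_{\{1\le\rho\le4\}}w^d\le C$, again independently of $T$.

Moreover, $w\to0$ at infinity on $\widehat E_T$. Indeed, on a compact fundamental set, finitely many $p_v$ carry all but $\varepsilon$ of the mass. For $x$ in this set we obtain $w(\gamma x)\le C_{T,\varepsilon}w(\gamma x_0)+\varepsilon$, and \eqref{eq:sum} applies. By \eqref{eq:balanced}, $\ell$ is proper on $\{1\le\rho\le r\}$.

\emph{Step 3: the degree.} Let $K=k+2$ and define $\beta:\widehat E_T\to\R^k$ by
\[\beta_i=(y_i^--Ky_i^+)_+-(y_i^+-Ky_i^-)_+.\]
Its zero set is compact by \eqref{eq:balanced}. In the interior, $\beta_i$ either vanishes or has the sign of $\ell_i$. So the degree of $(q,\ell,\rho)$ is, up to sign, the degree over $F\times\{0\}$ of $(q,\beta)$ restricted to $\partial\widehat E$.

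On $\partial\widehat E$ put $\zeta=\sum_v(\chi_v-K^{-1})_+(z(v)-o)$. At least one coefficient is positive at each point. Suppose $\beta\ne0$ at some point, and let $i$ be the last index with $\beta_i\ne0$. Then there is $\xi$ with $\xi_1=\dots=\xi_{i-1}=0$, $\xi_i\beta_i>0$ and $y_\xi<K^{-1}$. It follows that $\langle\xi,\beta\rangle>0$ and $\langle\xi,\zeta\rangle>0$. Hence the linear homotopy from $\beta$ to $\zeta$ has compact zero set. By (a), so does the linear homotopy from $\zeta$ to $\sum\chi_v(z(v)-o)$, and the degree is nonzero.

\emph{Step 4: smoothing.} Each of $w,y_i^\pm$ is the infimum of a sequence $(y_{\xi^j})_{j\ge1}$. Replace it by $(\sum2^{-j}y_{\xi^j}^{-p})^{-1/p}$. This function is smooth in the interior, and superharmonic by concavity. Its logarithmic gradient is a convex combination of those of the $y_{\xi^j}$, so the gradient estimate for positive harmonic functions gives (3). As $p\to\infty$ it converges locally uniformly to the infimum. Take $p$ so large that the approximation is close on the compact set $\{1\le\rho\le r,\ \max|\ell_i|\le L+1\}$. Inside that set, define $Z$ by $1<\rho<r$ and $\max|\ell_i|<L$, using the new functions. Then (1), (2) and (4) follow from the previous steps.
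\end{proof}

\section{Obstruction via prescribed mean curvature graphs}

We use Perelman's weighted scalar curvature
\[\cS(g,\varphi)=R_g-2\Delta\varphi-|\nabla\varphi|^2,\]
and write $\dv_\varphi$, $\Delta_\varphi$ for the operators of the measure $e^\varphi dV_g$. Integration by parts gives, for compactly supported $\psi$,
\begin{equation}\label{eq:ground}
\int4|\nabla\psi|^2+R_g\psi^2=\int|2\nabla\psi-\psi\nabla\varphi|^2+\cS(g,\varphi)\psi^2 .
\end{equation}

The first lemma replaces one $\mu$-bubble cut. The function $\lambda$ is the normal speed of an ordered family, and $\Phi$ records the position of the cut.

\begin{lemma}\label{lem:graph}
Let $(Y,g)$ be closed, let $\varphi,b$ be smooth with $|b|\le9$, let $\omega\ge0$ be bounded and measurable, and let $0<\delta<\frac12$. There are smooth functions $u,\hat\varphi,\Phi$ and $\lambda>0$ such that, with $\hat g=g+du^2$ and $A$ the second fundamental form of the graph of $u$,
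\begin{multline}\label{eq:graph}
\cS(\hat g,\hat\varphi)+\Phi^2-2|d\Phi|_{\hat g}\\
\ge\cS(g,\varphi)+b^2-5|db|_g-5\delta^2+|A|^2+|d\log\lambda|^2_{\hat g}+\frac{2\delta}{\lambda}.
\end{multline}
Furthermore $\pm\Phi>0$ where $b=\pm9$, $|d(\hat\varphi-\varphi-\log\lambda)|_{\hat g}\le2$, and, with an absolute constant $C$,
\begin{equation}\label{eq:speed}
\int\omega\lambda\,dV_{\hat g}\le C|\log\delta|\int\omega\,dV_g .
\end{equation}
\end{lemma}

\begin{proof}
Put $V(s)=2\log\cosh s$ and $h(s)=V'(s)+\delta^2\sinh s$. These satisfy the Riccati inequality
\begin{equation}\label{eq:ric}
2V''-V'^2+h^2-2h'=\delta^2\Big(2\cosh s-\frac4{\cosh s}\Big)+\delta^4\sinh^2s\ge-2\delta^2 .
\end{equation}
Give $Y\times\R$ the weight $\bar\varphi=\varphi-V(s)$. For $t\in[0,1]$ let $b_t=b+\delta t$ and $\mathfrak h=b_t-\frac45h(s)$. We seek graphs whose weighted mean curvature, for the upward normal $\nu$, equals $\mathfrak h$. With $\Theta=(1+|\nabla u|^2)^{-1/2}$ the equation is
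\begin{equation}\label{eq:pde}
-\dv_\varphi(\Theta\nabla u)-V'(u)\Theta+\tfrac45h(u)=b_t .
\end{equation}

Let $h(s_0)=15$, so that $s_0\le C|\log\delta|$. The constants $-s_0$ and $s_0$ are a subsolution and a supersolution. Run the flow
\[\partial_\tau u=\Theta^{-1}\big(\dv_\varphi(\Theta\nabla u)+b_t-\tfrac45h(u)\big)+V'(u)\]
from $u=-s_0$. By comparison, $|u|\le s_0$, and $u$ is nondecreasing in both $\tau$ and $t$. Since $h'\ge\delta^2$, at a spatial maximum of $|\nabla u|^2$ we have
\[\tfrac12\partial_\tau|\nabla u|^2\le C(g,\varphi,b)(1+|\nabla u|^2)-\tfrac45\delta^2|\nabla u|^3 .\]
So the gradient stays bounded and the flow is uniformly parabolic. It converges smoothly to a solution $u_t$ of \eqref{eq:pde}, nondecreasing in $t$.

Choose $t<1$ at which the monotone functions $\int u_t\,dV_g$ and $\int\omega u_t\,dV_g$ are differentiable, the second with derivative at most $2s_0\int\omega\,dV_g$. The difference quotients of $u_t$ are nonnegative and bounded in $L^1$. They solve linear uniformly elliptic equations with uniformly smooth coefficients and right side $\delta$. A subsequence therefore converges smoothly to a solution $\dot u\ge0$ of the linearized equation. The maximum principle gives $\dot u>0$. Set
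\[u=u_t,\quad\lambda=\Theta\dot u,\quad\hat\varphi=\varphi-V(u)+\log\lambda,\quad\Phi=\tfrac35h(u)+\tfrac43b_t .\]
Since $dV_{\hat g}=\Theta^{-1}dV_g$, we get \eqref{eq:speed}. The sign of $\Phi$ follows from $|h(u)|\le15$, and the gradient bound from $|V'|\le2$.

Let $P=|A|^2+(\overline{\Ric}-\bar\nabla^2\bar\varphi)(\nu,\nu)$. On the graph, the Gauss equation and the linearized equation read
\[\cS(\hat g,\bar\varphi)=\cS(g,\varphi)+2V''-V'^2+\mathfrak h^2+|A|^2-2P,\qquad
-\Delta_{\bar\varphi}\lambda-P\lambda=\lambda\,\partial_\nu\mathfrak h+\delta .\]
Adding $\log\lambda$ to the weight adds $-2\Delta_{\bar\varphi}\lambda/\lambda+|d\log\lambda|^2_{\hat g}$ to $\cS$. Thus
\[\cS(\hat g,\hat\varphi)=\cS(g,\varphi)+2V''-V'^2+\mathfrak h^2+2\partial_\nu\mathfrak h+|A|^2+|d\log\lambda|_{\hat g}^2+\frac{2\delta}\lambda .\]
Finally, $\mathfrak h^2+\Phi^2=h^2+\frac{25}9b_t^2\ge h^2+b^2-3\delta^2$, and
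\[-\partial_\nu\mathfrak h+|d\Phi|_{\hat g}\le h'\big(\tfrac45\Theta+\tfrac35\sqrt{1-\Theta^2}\big)+\tfrac73|db|_g\le h'+\tfrac73|db|_g .\]
Together with \eqref{eq:ric}, these give \eqref{eq:graph}.
\end{proof}

The topological input is a form of the Callias operator method; compare \cite{CZ,WXY}. For $\Phi:Z\to\R^n$ write $|d\Phi|_1=\sum|\nabla\Phi_i|$.

\begin{lemma}\label{lem:callias}
There is $\varepsilon_n>0$ with the following property. Let $Z^n$ be a spin manifold, possibly incomplete, with $R$ bounded below. Let $\Phi:Z\to\R^n$ be locally Lipschitz and proper of nonzero degree, with $|d\Phi|_1\le\varepsilon_n|\Phi|^2$ outside a compact set. Then there is no $c>0$ such that
\[\cQ(\psi):=\int4|\nabla\psi|^2+(R+|\Phi|^2-2|d\Phi|_1)\psi^2\ge c\int\psi^2\]
for all compactly supported $\psi$.
\end{lemma}

\begin{proof}
Choose a smooth $\Lambda\ge1$ with $|\Phi|\le\Lambda\le2|\Phi|$ and $|\nabla\Lambda|\le2\varepsilon_n\Lambda^2$ outside a compact set. The metric $g'=\Lambda^2g$ is complete. On the graded spinor bundle of $TZ\oplus\R^n$ let $\mathcal D=D+\frac12\hat c(\Phi)$, where $\hat c$ is self-adjoint Clifford multiplication by $\R^n$. Let $\mathcal D'$ be the same operator for $g'$ and $\Phi'=\Phi/\Lambda$.

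For small $\varepsilon_n$, the function $|\Phi'|^2-2|d\Phi'|_{1,g'}$ is uniformly positive at infinity. So $\mathcal D'$ is Fredholm \cite{Ang}. Its index is $\pm\deg\Phi$: scaling up the potential localizes the index at the zeros, and each nondegenerate zero contributes its sign. By conformal covariance, an $L^2$ element of its kernel gives a section $\sigma\ne0$ with $\mathcal D\sigma=0$ and $\int\Lambda|\sigma|^2dV_g<\infty$.

The Lichnerowicz formula and Kato's inequality give $\cQ(\chi|\sigma|)\le4\int|\nabla\chi|^2|\sigma|^2$ for compactly supported $\chi$. Let $\chi_T=\min(1,\sqrt{T/\Lambda})$. For $a>0$,
\[\cQ\big((\chi_T-a)_+|\sigma|\big)\le4\varepsilon_n^2\int_{\{\Lambda>T\}}\Lambda^2\chi_T^2|\sigma|^2<\infty .\]
The potential of $\cQ$ is at least $\Lambda^2/8-C$. Letting $a\to0$ and absorbing the right side, we bound $\int\Lambda^2\chi_T^2|\sigma|^2$ independently of $T$. Hence $\int\Lambda^2|\sigma|^2<\infty$, and the right side tends to zero as $T\to\infty$. This excludes $c>0$.
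\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:end}]
Suppose $R_g\ge0$ on $E$, and let $n=\dim E$. By \eqref{eq:d} we can choose a small $\eta>0$ and numbers $0<\theta<\mu<k$ with
\begin{equation}\label{eq:theta}
k+\frac{d^2}{1-2k\eta}\le(1-\eta)^2\theta^2 .
\end{equation}
Fix $0<\varepsilon<\min(\varepsilon_n/2,1/(8n))$. Let $\delta>0$ be small. Constants $c,C$ below do not depend on $\delta$.

Let $\kappa^2=\eta/200$. Take a smooth odd function $\tau$ with $0\le\tau'\le1$, with $\tau(s)=s$ on $[0,8]$ and $\tau=9$ on $[10,\infty)$. Define $L_0$ by $\delta\sinh(\kappa L_0)=10$. Apply Proposition \ref{prop:coord} with
\[r=4+\frac\pi{\varepsilon\delta},\qquad L=L_0+\frac{\pi C(r)}{2\varepsilon\delta}.\]

\emph{Step 1: $k$ cuts.} Let $\varphi_0=(1-2k\eta)\log w+\eta\sum_{i,\pm}\log y_i^\pm$. The coefficients add up to one, so superharmonicity and convexity give
\[\cS(g,\varphi_0)\ge(1-2k\eta)|\nabla\log w|^2+\frac\eta2\sum|\nabla\ell_i|^2 .\]
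Put $b_i=\tau(\delta\sinh\kappa\ell_i)$. Then
\[5|\nabla b_i|\le10\kappa(\delta+|b_i|)|\nabla\ell_i|\le\tfrac12(\delta^2+b_i^2)+\tfrac\eta2|\nabla\ell_i|^2 .\]

Embed a neighborhood of $\overline Z$ in a closed $n$-manifold by doubling, and extend $g$, $\varphi_0$ and the $b_i$, keeping $|b_i|\le9$. Apply Lemma \ref{lem:graph} $k$ times in succession. At the $i$-th step use $b=b_i$ and $\omega=1_{Z_0}w^d\lambda_1\cdots\lambda_{i-1}$, and call the output $u_i,\lambda_i,\Phi_i,A_i$. From now on, norms and integrals refer to the final metric $g_k$, and $\varphi$ is the final weight. Define
\begin{gather*}
f=d\log w+\sum\log\lambda_i,\qquad G=(1-2k\eta)|\nabla\log w|^2+\sum|\nabla\log\lambda_i|^2,\\
J=\sum\Big(\frac{b_i^2}2+\frac{2\delta}{\lambda_i}\Big)-6k\delta^2 ,
\end{gather*}
where $d$ is the number in \eqref{eq:d}. The metrics increase, so norms of differentials decrease. Adding the inequalities \eqref{eq:graph}, we get on $Z$
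\begin{equation}\label{eq:after}
\cS(g_k,\varphi)+\sum_{i=1}^k(\Phi_i^2-2|\nabla\Phi_i|)\ge G+\sum|A_i|^2+J .
\end{equation}
By \eqref{eq:theta} and the Cauchy--Schwarz inequality, and by \eqref{eq:speed} and (4),
\begin{equation}\label{eq:f}
|\nabla f|\le(1-\eta)\theta\sqrt G,\qquad\int_{Z_0}e^f\le C|\log\delta|^k .
\end{equation}
At a point where $J<2\delta^2$ we have $|b_i|\le C\delta$ and $\lambda_i\ge c/\delta$ for all $i$. There $|\ell_i|\le C$, so $w\ge c$ by (2). Thus
\begin{equation}\label{eq:J}
J<2\delta^2\quad\Longrightarrow\quad f\ge k|\log\delta|-C .
\end{equation}

\emph{Step 2: the radial potential.} Set
\begin{align*}
\Xi_0&=\frac\pi{2\varepsilon}\cot\frac{\pi(\rho-1)}2\ \text{ for }\rho<3,&\Xi_0&=-\infty\ \text{ for }\rho\ge3,\\
\Xi_1&=\delta\cot(\varepsilon\delta(\rho-4))\ \text{ for }\rho>4,&\Xi_1&=+\infty\ \text{ for }\rho\le4,\\
\Xi_2&=\delta\sinh\frac{\mu|\log\delta|-f}\theta,&\Phi_0&=\max(\Xi_0,\min(\Xi_1,\Xi_2)).
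\end{align*}
The first two are solutions of Riccati equations that blow up at both ends, as used to confine $\mu$-bubbles in \cite{Gro,Chen}. The function $\Phi_0$ is locally Lipschitz on $Z$. It tends to $+\infty$ as $\rho\to1$ and to $-\infty$ as $\rho\to r$. Since $|\nabla\Xi_2|=(\delta^2+\Xi_2^2)^{1/2}|\nabla f|/\theta$, the first part of \eqref{eq:f} gives, almost everywhere,
\[2|\nabla\Phi_0|\le(1-\eta)(\delta^2+\Phi_0^2+G)+C1_{\{\rho<3\}} .\]
Let $W=\cS(g_k,\varphi)+\sum_{i=0}^k(\Phi_i^2-2|\nabla\Phi_i|)$. By \eqref{eq:after},
\[W\ge\eta G+\sum|A_i|^2+\big(\eta\Phi_0^2+J-\delta^2-C1_{\{\rho<3\}}\big).\]

We estimate the last bracket, recalling that $J\ge-6k\delta^2$. Where $\rho\ge3$ and $J<2\delta^2$, \eqref{eq:J} and $\mu<k$ show that $\Phi_0/\delta\le\Xi_2/\delta\to-\infty$ uniformly as $\delta\to0$. So the bracket is at least $\delta^2$ on $\{\rho\ge3\}$. Next let
\[\cB=Z_0\cap\{f>\tfrac12(\mu-\theta)|\log\delta|\}.\]
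On $Z_0\setminus\cB$ we have $\Phi_0\ge\Xi_2\ge\delta\sinh(\frac{\mu+\theta}{2\theta}|\log\delta|)$. This tends to $+\infty$ because $\mu>\theta$. Hence, for small $\delta$,
\begin{equation}\label{eq:W}
W\ge\delta^2+\eta G+\sum|A_i|^2+1_{Z_0\setminus\cB}-C1_{\cB\cap\{\rho<3\}} .
\end{equation}
The second part of \eqref{eq:f} gives $\vol(\cB)^{2/n}\le\delta^{2a}$ for a fixed $a>0$.

\emph{Step 3: absorbing $\cB$.} For $\psi$ compactly supported in $Z$, put
\[\cE=\int|2\nabla\psi-\psi\nabla\varphi|^2+\Big(\delta^2+\eta G+\sum|A_i|^2+1_{Z_0\setminus\cB}\Big)\psi^2 .\]
Embed a compact neighborhood of $\{\rho\le4\}\subset E$ isometrically in a Euclidean space. Appending the coordinates $u_1,\dots,u_k$ gives an isometric immersion of $(Z_0,g_k)$. Its mean curvature is at most $C(1+\sum|A_i|)$. Also $|\nabla\varphi|^2\le C(1+G)$ on $Z_0$, by (3) and Lemma \ref{lem:graph}.

Let $\chi=\chi(\rho)$ be a cutoff equal to $1$ for $\rho\le3$ and to $0$ for $\rho\ge\frac72$. Fix $p$ with $a(p-1)\ge3$, and let $I=\int_\cB\chi^{2p-2}\psi^2$. The Michael--Simon inequality \cite{MS} yields
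\[\|\chi^p\psi\|_{2n/(n-2)}^2\le C(\cE+I).\]
Since $\chi^{2p-2}\le\delta^{-a}\chi^{2p}+\delta^3$, H\"older's inequality gives $I\le C\delta^a(\cE+I)+\delta\cE$. So $I=o(1)\cE$ as $\delta\to0$. By \eqref{eq:ground} and \eqref{eq:W}, we can fix $\delta$ so that, for all such $\psi$,
\begin{equation}\label{eq:pos}
\int4|\nabla\psi|^2+\Big(R_{g_k}+\sum_{i=0}^k(\Phi_i^2-2|\nabla\Phi_i|)\Big)\psi^2\ge\frac{\delta^2}2\int\psi^2 .
\end{equation}

\emph{Step 4: the contradiction.} For $1\le i\le k$, add to $\Phi_i$ the function
\[\Psi_i=\delta\operatorname{sgn}(\ell_i)\tan\big(\varepsilon\delta(|\ell_i|-L_0)_+/C(r)\big).\]
Where $\Psi_i\ne0$ we have $b_i=\pm9$, so $\Phi_i\Psi_i\ge0$. Also $|\nabla\Psi_i|\le\varepsilon(\delta^2+\Psi_i^2)$. The potential in \eqref{eq:pos} therefore drops by at most $2\varepsilon\delta^2$ for each $i$.

The map $q$ is Lipschitz on $Z$. By enlargeability, there are an open set $O$ in a spin covering of $F$ and a proper map $x:O\to(-1,1)^{\dim F}$ of nonzero degree such that $|\nabla x_j|\le2\varepsilon\delta/\pi$ on the fiber product $Z'=Z\times_FO$. The functions $\Phi_{k+j}=\delta\tan(\pi x_j/2)$ satisfy the same gradient inequality as the $\Psi_i$. Inequality \eqref{eq:pos} lifts to $Z'$, as one sees by applying it to the fiberwise $\ell^2$-norm of a test function.

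The manifold $Z'$ is spin, being open in $O\times\widetilde B\times(0,\infty)$, and its scalar curvature is bounded. Each of the $n$ components of $\Phi=(\Phi_0,\dots,\Phi_{n-1})$ tends to opposite infinities at the two corresponding faces. By (1), $\Phi$ is proper and has nonzero degree. Outside a compact set, $|d\Phi|_1\le2\varepsilon|\Phi|^2$. Finally,
\[\cQ(\psi)\ge(\tfrac12-2n\varepsilon)\delta^2\int\psi^2 .\]
This contradicts Lemma \ref{lem:callias}.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Up to isogeny, $\mathbf G$ is obtained by restriction of scalars from an absolutely almost simple group of rank two over a number field. We claim that some maximal $\Q$-parabolic subgroup $\mathbf P$ has a Levi subgroup whose unique isotropic almost simple factor is isogenous to $\SL_2(D)$, for a division algebra $D$. By Tits's classification \cite{Tits}, there are three cases.
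\begin{itemize}
\item The group is $\SL_3(D)$. Take the stabilizer of a plane.
\item The group is the special unitary group of a Hermitian or skew-Hermitian form of Witt index two over a division algebra $D$. This includes quadratic and symplectic forms. Take the stabilizer of a totally isotropic plane. Its Levi subgroup is built from $\mathrm{GL}_2(D)$ and the group of the anisotropic part of the form.
\item The group is split of type $G_2$, or quasi-split of triality type $D_4$. The Levi subgroup of the long simple relative root has derived group $\SL_2$.
\end{itemize}

We use the standard structure of rational parabolic subgroups \cite[Chapter III]{BJ}. Passing to a finite cover, assume that $\Gamma$ is neat. The horospherical decomposition is
\[\mathbf G(\R)/K\cong N_P\times X'\times\Omega\times\R .\]
Here $N_P$ is the unipotent radical, and $\Omega$ is the symmetric space of $\SL_2(D\otimes\R)$. The factor $X'$ is the symmetric space, with possible Euclidean factor, of the anisotropic part of the Levi subgroup. The group $\Gamma_P=\Gamma\cap\mathbf P(\Q)$ acts trivially on $\R$.

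After replacing $\Gamma_P$ by a subgroup of finite index, it acts on $\Omega$ through a torsion-free arithmetic subgroup $\Gamma'<\SL_2(D)$. The kernel acts cocompactly on $N_P\times X'$, by Godement's criterion. Therefore $M$ is covered by $Y\times\R$, where $Y\to\Gamma'\backslash\Omega$ is a fiber bundle. Its fiber $F$ is a nilmanifold bundle, hence an iterated torus bundle, over a closed nonpositively curved manifold.

The fiber $F$ is enlargeable, using its universal cover. For a nonpositively curved manifold, the rescaled inverse exponential map provides the coordinates. For a torus bundle over an aspherical base, first choose the coordinates on the universal cover of the base, and shrink the cube so that their domain is relatively compact. Over this domain the lifted torus coordinates are Lipschitz, and we multiply them by a small constant.

The manifold $Y\times\R$ is the interior of $Y_0\times[0,1]$, where $Y_0$ is the part of $Y$ over the compact core of $\Gamma'\backslash\Omega$. So its end is $X\times[0,\infty)$, where $X$ is the double of $Y_0$. This is an $F$-bundle over the double of the compact core, which is admissible by Proposition \ref{prop:adm}. A complete metric with $R\ge0$ on $M$ would lift to one on this end, contradicting Theorem \ref{thm:end}.
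\end{proof}

\begin{remark}\label{rem:E}
The hypotheses on $\mathbf G$ were used only to find $\mathbf P$. The conclusion holds for every semisimple group of $\Q$-rank two with a maximal parabolic subgroup of this kind. In particular it holds for the product of a $\Q$-rank one arithmetic manifold with an arithmetic quotient attached to $\SL_2(D)$, such as a Hilbert modular variety. For the remaining groups we lack an analogue of Lemma \ref{lem:hull}.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Ang} N. Anghel, \emph{An abstract index theorem on noncompact Riemannian manifolds}, Houston J. Math. 19 (1993).
\bibitem{BW} J. Block and S. Weinberger, \emph{Arithmetic manifolds of positive scalar curvature}, J. Differential Geom. 52 (1999).
\bibitem{BJ} A. Borel and L. Ji, \emph{Compactifications of symmetric and locally symmetric spaces}, Birkh\"auser, 2006.
\bibitem{Buc} M. Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\SL_3\R/\mathrm{SO}(3)$}, Geom. Dedicata 125 (2007).
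\bibitem{Chang} S. Chang, \emph{Coarse obstructions to positive scalar curvature in noncompact arithmetic manifolds}, J. Differential Geom. 57 (2001).
\bibitem{CZ} S. Cecchini and R. Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024).
\bibitem{Chen} S. Chen, \emph{Optimal decay constant for complete manifolds of positive scalar curvature with quadratic decay}, arXiv preprint, 2025.
\bibitem{CLX} O. Chodosh, Y. Lai and K. Xu, \emph{3-manifolds with positive scalar curvature and bounded geometry}, arXiv preprint, 2025.
\bibitem{CF} C. Connell and B. Farb, \emph{The degree theorem in higher rank}, J. Differential Geom. 65 (2003).
\bibitem{Gro} M. Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in scalar curvature, World Scientific, 2023.
\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
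\bibitem{HW} D. Haussler and E. Welzl, \emph{$\varepsilon$-nets and simplex range queries}, Discrete Comput. Geom. 2 (1987).
\bibitem{LS} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. 197 (2006).
\bibitem{Lott} J. Lott, \emph{Remark about scalar curvature on certain noncompact manifolds}, arXiv:2601.02726.
\bibitem{McM} P. McMullen, \emph{The maximum numbers of faces of a convex polytope}, Mathematika 17 (1970).
\bibitem{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{OAI} OpenAI, \emph{An integral scalar curvature bound for real simplicial volume}, preprint, 2026, github.com/openai/math.
\bibitem{Sav} R. P. Savage, \emph{The space of positive definite matrices and Gromov's invariant}, Trans. Amer. Math. Soc. 274 (1982).
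\bibitem{Tits} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9 (1966).
\bibitem{WXY} J. Wang, Z. Xie and G. Yu, \emph{A proof of Gromov's cube inequality on scalar curvature}, J. Differential Geom. 128 (2024).
\bibitem{YZ} J. You and H. Zhang, \emph{On the classification of 3-manifolds admitting positive scalar curvature}, arXiv:2612.20634.
\end{thebibliography}

\end{document}
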